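# Optimal convergence rates for the surface tension of random ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferromagnetic spin energies on a stationary random lattice homogenize to an anisotropic perimeter. The surface tension is the limit of a minimal-cut problem in cubes of side $L$. We prove rates for this limit in every dimension $d$. In every direction the relative error is at most $L^{-1+1/d}$, up to logarithms. It is at most $L^{-1+o(1)}$, which is optimal, in almost every direction when $d\ge4$, and in every direction for isotropic media when $d\ge3$. In three-dimensional isotropic media, minimizing domain walls stay within $L^{1/2+o(1)}$ of a plane. We also prove Γ-convergence with an algebraic rate.

## 1. Introduction

### The model

Let $d\ge2$. A point $x\in\mathbb R^d$ lies in the *cell* $[x]\in\mathbb Z^d$, its integer part. A *network* is a set $\Sigma\subset\mathbb R^d$ with symmetric weights $J:\Sigma\times\Sigma\to[0,\Lambda]$, where $\Lambda$ is a fixed integer. We consider random networks with two properties.

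**(A1)** Each cell contains between $1$ and $\Lambda$ points, and $J(x,y)=0$ if $|x-y|>\Lambda$. Any two points in equal or touching cells are joined by a path of at most $\Lambda$ edges of weight at least $1/\Lambda$.

**(A2)** The network is a $\mathbb Z^d$-equivariant function of i.i.d. variables $(\omega_k)_{k\in\mathbb Z^d}$. For each $\rho\ge1$, with probability at least $1-\Lambda e^{-\rho/\Lambda}$, the points of the cell $0$ and their weighted edges agree with a function of $(\omega_k)_{|k|_\infty\le\rho}$.

One example is $\mathbb Z^d$ with i.i.d. weights in a compact subinterval of $(0,\infty)$. After rescaling, so are the perturbed lattices and the random parking lattice of Alicandro, Cicalese and Ruf [ACR, §6], with finite-range interactions. For random parking, (A2) follows from the exponential stabilization proved in [SPY].

A network is *isotropic* if its law is rotation invariant. Random parking with distance-dependent weights is isotropic [GP].

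Let $\nu$ be a unit vector, and let $Q^\nu_L$ be a cube of side $L$ centred at $0$ with two faces orthogonal to $\nu$. Fix $b\ge\Lambda$. The *cell formula* is
$$\tau_L(\nu)=\min_u\ \tfrac12\sum_{x,y\in\Sigma\cap Q_L^\nu}J(x,y)|u(x)-u(y)|.$$
The minimum is over $u:\Sigma\to\{0,1\}$ with $u(x)=1_{\{x\cdot\nu>0\}}$ whenever $\operatorname{dist}(x,\mathbb R^d\setminus Q^\nu_L)\le b$.

### Previous results

The ratio $\tau_L(\nu)/L^{d-1}$ converges to a surface tension $\phi(\nu)$. The rescaled energies Γ-converge to
$$P_\phi(E)=\int_{\partial^*E}\phi(\nu_E)\,d\mathcal H^{d-1}.$$
This is the main theorem of [ACR]; see also [BP, CDSZ]. On $\mathbb Z^d$, $\phi$ is the flow constant of first-passage percolation [K1, Z, RT].

The random fluctuation $\tau_L-\mathbb E\tau_L$ and its variants have been bounded in [RT, BR, DG]. The *systematic error* $\mathbb E\tau_L-\phi L^{d-1}$ is harder, since subadditivity bounds it only from below.

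- For $d=2$, interfaces are paths. Alexander [Al], improving on Kesten [K2], obtained the bound $O(L^{1/2}\log L)$ on $\mathbb Z^2$.
- For uniformly convex bulk energies, rates are due to Armstrong and Smart [AS].

Neither method applies to surfaces. Bach and Ruf [BR] single out both the systematic error and a convergence rate for minimizers as open problems. To my knowledge, no rate valid for general directions was known in any dimension $d\ge3$.

### Results

We write $a\lesssim a'$ for $a\le\lambda a'$. Here $\lambda$ denotes a factor $C(\log N)^C$, and $N\ge2$ is the largest length under consideration. Like the constants $c$ and $C$, the factor $\lambda$ is deterministic and may change from line to line. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-n})$ for every $n$. We assume (A1) and (A2) throughout.

**Theorem A (every direction).** Uniformly in $\nu$,
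$$-CL^{d-2}\le \mathbb E\tau_L(\nu)-\phi(\nu)L^{d-1}\lesssim L^{d-2+1/d}.$$
Also, w.o.p. $|\tau_L(\nu)-\mathbb E\tau_L(\nu)|\lesssim L^{(d-1)/2}$.

The one-homogeneous extension of $\phi$ is a norm. By Alexandrov's theorem, for almost every $\nu$ there are $\zeta\in\mathbb R^d$ and $C$ such that
$$0\le\phi(q)-\zeta\cdot q\le C|q-\nu|^2\qquad\text{for all }q\in\mathbb R^d.\tag{1.1}$$
In isotropic media this holds for every $\nu$.

**Theorem B (almost every direction).** If $\nu$ satisfies (1.1), then for every $\epsilon>0$,
$$\mathbb E\tau_L(\nu)-\phi(\nu)L^{d-1}\le C_{\nu,\epsilon}\begin{cases}L^{d-2+\epsilon},&d\ge4,\\ L^{6/5+\epsilon},&d=3.\end{cases}$$

**Theorem C (isotropic media in dimension three).** Let $d=3$, let the network be isotropic, and let $\epsilon>0$. Then
$$|\mathbb E\tau_L(\nu)-\phi(\nu) L^2|\le C_\epsilon L^{1+\epsilon}.$$
Moreover, w.o.p. every minimizer for $\tau_L(\nu)$ equals $1_{\{x\cdot\nu>0\}}$ at all points with $|x\cdot\nu|>L^{1/2+\epsilon}$.

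The exponent $d-2$ for the systematic error cannot be lowered (Remark 7). The height bound has the same exponent $1/2$ as the bound proved in [DEHP] for graphs with a quadratic elastic energy. That model has an exact shift symmetry. Ours has none, and our surfaces may have overhangs.

For finite $Z\subset\Sigma$, let $\mathcal F(Z)=\sum_{x\in Z,\,y\notin Z}J(x,y)$, and let $[Z]\subset\mathbb R^d$ be the union of the unit cells that meet $Z$.

**Theorem D (Γ-convergence with a rate).** W.o.p. the following holds for all $1\le M\le N$, with $\delta=\lambda M^{-1/4}$.

1. For every $Z\subset\Sigma\cap[-N,N]^d$ there is a set $E$ with $P_\phi(E)+M^{-1}|E\triangle[Z]|\le(1+\delta)\mathcal F(Z)$.
2. For every $E\subset[-N,N]^d$ of finite perimeter there is a finite $Z$ with $\mathcal F(Z)+M^{-1}|E\triangle[Z]|\le(1+\delta)P_\phi(E)$.

Rescale by $\varepsilon=1/N$ and take $M=N^{4/5}$. This gives both Γ-convergence inequalities with energy and $L^1$ errors $\lesssim\varepsilon^{1/5}$, uniformly over sets of bounded energy.

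I do not obtain the optimal exponent for anisotropic media in $d=3$, or in directions where (1.1) fails.

### Method

We cut a very large minimizing surface into pieces with flat boundary values, at small cost. There are three steps.

1. Near the cuts, the surface lies in a random corridor that has a short description. By concentration, the minimal energy in that corridor is close to its mean, computed as if the corridor were deterministic.
2. This mean is a convex function of the corridor. Jensen's inequality replaces the random corridor by its average, which is flat by stationarity.
3. By submodularity, a surface in a flat corridor can be pinned using a gently sloping barrier. The barrier is built from cell problems at a smaller scale, so the estimate can be iterated.

Counting coarse descriptions goes back to [K1, K2, Al, Z]. Density estimates and the convex cell problem are standard in periodic media [CL, CT]. The simultaneous treatment of fixed and free boundary conditions in Section 5 is in the spirit of [AS].

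## 2. Tools

### Notation and elementary facts

Distances between cells are taken in the sup norm, and $B_r(k)$ is the closed ball. A subset of $\mathbb R^d$ is identified with the cells $k\in\mathbb Z^d$ that it contains. A set of cells is identified with the points of $\Sigma$ in those cells.

A *cell function* $g:\mathbb Z^d\to\mathbb R$ is viewed on $\Sigma$ as $g([x])$. Conversely, $\hat u(k)$ is the value of $u$ at the lexicographically first point of the cell $k$. We write $\nabla$ for the forward difference gradient, $\ell_p(k)=p\cdot k$, and $Q_r=[0,r)^d$. *Binary* means $\{0,1\}$-valued.

Let $\kappa_0=\Lambda^2+2$ and $\kappa=\kappa_0+\Lambda$. Define
$$F(u,k)=\frac1{2\,\#B_{\kappa_0}(0)}\sum_{x\in B_{\kappa_0}(k)}\sum_yJ(x,y)|u(x)-u(y)|,\qquad F(u,A)=\sum_{k\in A}F(u,k).$$
Then $F(u,\mathbb Z^d)$ is the total energy. By (A1),
$$c\operatorname{osc}_{B_1(k)}u\le F(u,k)\le C\operatorname{osc}_{B_\kappa(k)}u.\tag{2.1}$$
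The functional $F(\cdot,A)$ is a seminorm and is Lipschitz in $\ell^1$. It satisfies the coarea formula and is submodular:
$$F(u,A)=\int F(1_{\{u>t\}},A)\,dt,\qquad F(u\wedge v,A)+F(u\vee v,A)\le F(u,A)+F(v,A).$$

**Level sets.** The minimum of $F(u,A)$ under constraints $g^-\le u\le g^+$ on a given set equals the integral over $t$ of the binary minima under the constraints $1_{\{g^->t\}}\le u\le1_{\{g^+>t\}}$. One inequality is the coarea formula. For the other, superpose the binary minimizers and use the triangle inequality. In particular, almost every level set of a minimizer is a minimizer.

**Dirichlet problems.** Let $A^\circ=\{k:B_\kappa(k)\subset A\}$. Let $\partial A$ be the set of cells within $3\kappa$ of both $A$ and its complement, and let $A^+=A\cup\partial A$. For a cell function $g$, put
$$m(A,g)=\min\{F(u,A):u=g\text{ off }A^\circ\}.$$
By truncation, we may take minimizers with values on $A$ between $\min_Ag$ and $\max_Ag$. We choose them by a measurable rule that commutes with translations and with adding constants. Minimizers in disjoint sets can be inserted into $g$ simultaneously, because a change in $A^\circ$ affects $F(u,k)$ only for $k\in A$.

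Hence
$$a_r(p)=r^{-d}\,\mathbb E\,m(Q_r,\ell_p)$$
decreases along dyadic $r$. We take its limit as the definition of $\phi(p)$. It is a norm by (2.1), and Theorem A identifies it with the surface tension. Sums over $r$ always run over powers of two.

### Bounds on mean energies

**Lemma 1.** For every finite $A$ and cell function $g$,
$$\mathbb E\,m(A,g)\ge\phi\Big(\sum_A\nabla g\Big)-C\sum_{\partial A}|\nabla g|.$$

*Proof.* Put $q=\sum_A\nabla g$, $\eta=\sum_{\partial A}|\nabla g|$ and $g_y=g(\cdot-y)$. Let $u_y$ be the minimizer for $m(A+y,g_y)$, and set
$$U=\ell_q+\sum_{y\in\mathbb Z^d}(u_y-g_y).$$
Then $U-\ell_q$ is bounded and stationary. Resetting $U$ to $\ell_q$ off $Q_r^\circ$ and letting $r\to\infty$ gives $\phi(q)\le\mathbb EF(U,0)$.

Only $y\in-A$ contribute to $U$ on $B_\kappa(0)$. For $j\in B_\kappa(0)$,
$$\sum_{k\in A}\big(g(k+j)-g(k)\big)=q\cdot j+O(\eta).$$
So $U=\text{const}+\sum_{y\in-A}u_y+O(\eta)$ on $B_\kappa(0)$. Therefore
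$$\mathbb EF(U,0)\le\sum_{y\in-A}\mathbb EF(u_y,0)+C\eta=\mathbb E\,m(A,g)+C\eta.\qquad∎$$

Put $D_s(q)=1+\sum_{r\le s}r\,(a_r(q)-\phi(q))$.

**Lemma 2.** (a) Let $T$ be convex with diameter at most $Cs$. Let $g$ be $C$-Lipschitz, and affine on $T$ with gradient $q$. Then
$$\mathbb E\,m(T,g)\le\phi(q)|T|+Cs^{d-1}D_s(q).$$

(b) Let $P\subset\{x\cdot\nu=t_0\}$ be convex with diameter at most $Cs$. Let $e$ be a unit vector with $e\cdot\nu\ge1/2$, and let $Z=P+[-s,s]e$. Then
$$\mathbb E\,m(Z,1_{\{\ell_\nu>t_0\}})\le\phi(\nu)\mathcal H^{d-1}(P)+Cs^{d-2}D_s(\nu).$$

*Proof.* (a) Partition $T^\circ$ into maximal dyadic cubes of side at most $s$. A cube of side $r\le s/2$ lies within $Cr$ of the boundary of $T$. So there are at most $C(s/r)^{d-1}$ cubes of side $r$. Insert the minimizer in each cube. The remaining cells cost $Cs^{d-1}$.

(b) Let $P'$ consist of the points of $P$ at distance at least a large constant from its relative boundary. Let $R=P'+[-s/3,s/3]e$. For $|\sigma|\le s/3-C$, put $t=t_0+\sigma e\cdot\nu$ and $y=[\sigma e]$.

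Translation by $-y$ maps $R$ into $Z$ and changes the level $t$ to $t_0+O(1)$. Extend a minimizer in $R-y$ by its flat data, and correct the level off $Z^\circ$. This costs $Cs^{d-2}$. By stationarity,
$$\mathbb E\,m(Z,1_{\{\ell_\nu>t_0\}})\le\mathbb E\,m(R,1_{\{\ell_\nu>t\}})+Cs^{d-2}.$$
Now average over $t$. By the level-set identity, the integral of the first term on the right is at most $\mathbb E\,m(R,\ell_\nu)$. Apply (a). ∎

### Concentration

A *problem* $\pi$ consists of a set $A\subset B_N(0)$ and prescribed values $0$ or $1$ on some cells. Its value $m(\pi)$ is the minimum of $F(u,A)$ over admissible binary $u$. Its *size* is the least $V\ge1$ with the following property: in every network satisfying (A1), some minimizer is nonconstant on $B_\kappa(k)$ for at most $V$ cells $k\in A$.

Comparison with $g$ and (2.1) show that a binary Dirichlet problem $m(A,g)$ has size at most $1+C\sum_{A^+}|\nabla g|$.

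**Lemma 3.** Let $\mathcal P_n$, $n\ge1$, be deterministic families of problems with $\#\mathcal P_n\le N^{Cn}$. Then w.o.p., for all $n$ and all $\pi\in\mathcal P_n$,
$$|m(\pi)-\mathbb E\,m(\pi)|\lesssim\sqrt{n\operatorname{size}(\pi)}.$$

*Proof.* Talagrand's convex distance inequality [T, Theorem 4.1.1] states that, for a product measure,
$$\mathbb P(\mathcal A)\,\mathbb P\big(d_T(\cdot,\mathcal A)\ge t\big)\le e^{-t^2/4},\qquad d_T(\omega,\mathcal A)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \inf_{\omega'\in\mathcal A}\sum_j\alpha_j1_{\{\omega_j\ne\omega_j'\}}.$$
We treat all coordinates outside $B_{2N}(0)$ as a single coordinate.

Let $\rho=(\log N)^2$. Let $\mathcal G$ be the event that all cells of $B_{N+\kappa}(0)$ agree with their approximations in (A2). It holds w.o.p.

Take $\omega,\omega'\in\mathcal G$, and let $u$ be a minimizer for $\omega$ as in the definition of $V=\operatorname{size}(\pi)$. Let $\Gamma$ be the set of $k\in A$ such that $u$ is nonconstant on $B_\kappa(k)$. Transfer $u$ to the network $\omega'$, using the value $\hat u$ in cells whose points have changed. The local energy changes only at those $k\in\Gamma$ for which $\omega\ne\omega'$ on $B_{\rho+\kappa}(k)$. Thus
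$$m(\omega')\le m(\omega)+C\sum_j\alpha_j1_{\{\omega_j\neq\omega'_j\}},\qquad\alpha_j=\#(\Gamma\cap B_{\rho+\kappa}(j)),$$
and $\sum_j\alpha_j^2\le C\rho^{2d}V$. Consequently, for all $a$ and all $t>0$,
$$\mathbb P(\mathcal G,\,m\le a)\ \mathbb P(\mathcal G,\,m\ge a+t)\le\exp\big(-ct^2/(\rho^{2d}V)\big).$$
So, given $\mathcal G$, the value $m$ has Gaussian tails at scale $\rho^d\sqrt V$ around its conditional median. Since $m\le CN^d$, that median is within $C\rho^d\sqrt V$ of $\mathbb Em$. Take $t=\rho^d\sqrt{nV}\log N$ and sum over $\pi$ and $n$. ∎

**Corollary 4.** W.o.p., for all axis-parallel boxes $A\subset B_N(0)$ and all binary $u$,
$$\phi\Big(\sum_A\nabla\hat u\Big)-F(u,A)\lesssim\sqrt{F(u,\partial A)\,F(u,A^+)}.$$

*Proof.* Let $n=F(u,\partial A)$. If $n=0$, then $\sum_A\nabla\hat u=0$. Otherwise $n\ge c$.

We have $m(A,\hat u)\le F(u,A)+Cn$. This problem is determined by $A$, one value of $\hat u$, and the at most $Cn$ jumps of $\hat u$ near the boundary. It therefore belongs to a family of $N^{Cn}$ problems. Its size is at most $CF(u,A^+)$. Apply Lemmas 3 and 1. ∎

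### Density

Call $P\subset\Sigma$ *thick* if $B_r([x])$ contains at least $cr^d$ points of $P$ for all $x\in P$ and $r\ge1$. The thick sets we use are half-spaces and the two halves of the exterior of a cube. For these, $c$ is uniform.

**Lemma 5.** Let $u$ be binary and equal to $i$ on a thick set $P_i$, for $i=0,1$. Suppose that no change in $B_{2r}(k)$ respecting these constraints lowers the energy. If $u$ is nonconstant on $B_r(k)$, then
$$F(u,B_{3r}(k))\ge c_0r^{d-1}.$$

*Proof.* By the Poincaré inequality and (2.1), it suffices to show that $u$ takes each value at $cr^d$ points of $B_{3r}(k)$. By symmetry, consider the value $1$. If $B_{2r}(k)$ meets $P_1$, use thickness.

Otherwise choose $x\in B_r(k)$ with $u(x)=1$. Put $E_j=\{u=1\}\cap B_j([x])$ and $v_j=\#E_j$. For $j\le r$ we may set $u=0$ on $E_j$. So the weight of the edges from $E_j$ to $\{u=0\}$ is at most the weight of the edges from $E_j$ to $\{u=1\}\setminus E_j$. The latter is at most $C(v_{j+\kappa}-v_j)$.

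The isoperimetric inequality in $\mathbb Z^d$ and (2.1) give $v_j^{1-1/d}\le C(v_{j+\kappa}-v_j)$. Hence $v_r\ge cr^d$. ∎

## 3. The pinning estimate

Write $k=(k',k_d)$. By homogeneity, evenness and relabelling of coordinates, it suffices to consider $p$ with $p_d\ge1/2$ and $|p|_\infty\le2$. Let $L$ be dyadic and $N=L^2$.

**A stationary almost-minimizer.** Tile $\mathbb Z^d$ by cubes of side $N^2$, with a uniform random shift independent of the network. In each tile $K$, let $U$ minimize $F(\cdot,K)$ subject to
$$U=\ell_p\text{ off }K^\circ,\qquad |U-\ell_p|\le2dN.$$
The network, the tiling and $U-\ell_p$ are jointly stationary. Inserting Dirichlet minimizers in subcubes of side $N$ gives a competitor, so
$$\mathbb EF(U,0)\le a_N(p).\tag{3.1}$$

If $B_{2r}(0)$ lies in some $K^\circ$, Lemma 5 applies to almost every level set of $U$. Integration over the levels gives $\operatorname{osc}_{B_r(0)}U\le Cr^{1-d}F(U,B_{3r}(0))$. The opposite event has probability at most $Cr/N^2$, and on it the oscillation is at most $C(N+r)$. Thus
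$$\mathbb E\operatorname{osc}_{B_r(0)}U\le Cr\qquad(r\ge1).\tag{3.2}$$

For integers $2\le H\le w\le L$, put
$$\mathcal B=\{k:|k'|_\infty\le w,\ |p\cdot k|\le H+2d\},\qquad h=\mathbb E\operatorname{osc}_{\mathcal B}U.$$
If $H=w$, then $h\le CH$ by (3.2).

Fix $\zeta$ with $\zeta\cdot q\le\phi(q)$ for all $q$, and put $e_r(q)=a_r(q)-\zeta\cdot q\ge0$.

**Proposition 6.** Let $s$ be an integer with $12\kappa\le s\le L/4$. Suppose $h\lesssim H$ and $h\le Cs$. Then
$$L\,\big(a_L(p)-a_{L^2}(p)\big)\lesssim\sqrt{\frac L{w^{d-2}}}+\Xi,\qquad \Xi=1+\max_{|q-p|\le2h/s}\ \sum_{r\le s}r\,e_r(q).$$

*Proof.* Let $W$ be the set of $k\in Q_N^+$ having some coordinate within $3\kappa$ of $L\mathbb Z+\{0,s,-s\}$. This set is connected. For deterministic cell functions $g^-\le g^+$, define
$$\mu(g^-,g^+)=\mathbb E\min\{F(u,Q_N):g^-\le u\le g^+\text{ on }W\}.$$
The function $\mu$ is jointly convex, and it decreases when the constraints are relaxed.

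*Step 1: a corridor with a short description.* Partition $\mathbb Z^d$ into the bricks
$$\{k:k'\in wz+[0,w)^{d-1},\ jH\le p\cdot k<(j+1)H\},\qquad z\in\mathbb Z^{d-1},\ j\in\mathbb Z.$$
Each brick has at least $cw^{d-1}H$ cells and diameter at most $Cw$. So at most $CN^d/(Lw^{d-2}H)$ bricks meet $W$.

Let $G^-(k)$ and $G^+(k)$ be the minimum and maximum of $U$ over the cells within distance $1$ of the brick containing $k$. Those cells lie in $k+\mathcal B$. With $h^-=\mathbb E\min_{\mathcal B}U$, stationarity gives
$$\ell_p+h^-\le\mathbb EG^-\le\mathbb EG^+\le\ell_p+h^-+h.\tag{3.3}$$

At level $t$, give a brick meeting $W$ the label $1$ if $G^->t$, and the label $0$ if $G^+\le t$. Call it free otherwise. Let $n_t$ be the number of free bricks. Then
$$\mathbb E\int n_t\,dt\le\frac{CN^dh}{Lw^{d-2}H}\lesssim\frac{N^d}{Lw^{d-2}}.\tag{3.4}$$

The bricks meeting $W$ form a connected graph of bounded degree, and neighbours cannot carry the labels $0$ and $1$. A labelling is therefore determined by its free bricks and the labels of their neighbours, or by one label if no brick is free. So at most $N^{C(n+1)}$ labellings have $n$ free bricks.

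*Step 2: averaging the corridor.* The labelling at level $t$ defines a problem for which $u_t=1_{\{U>t\}}$ is admissible. The cell function $\hat u_t$ is admissible in every network. By (2.1), the problem has size at most $C(F(u_t,Q_N)+N^{d-1})$.

Only levels $|t|\le CN$ contribute. By the level-set identity and Lemma 3, w.o.p.
$$\mu(G^-,G^+)\le F(U,Q_N)+\lambda\int_{-CN}^{CN}\sqrt{(n_t+1)\big(F(u_t,Q_N)+N^{d-1}\big)}\,dt.$$
The left side is the deterministic function $\mu$ evaluated at a random argument. It is always at most $N^C$, so the exceptional event is negligible in expectation.

Take expectations. On the right, use Cauchy–Schwarz, (3.1) and (3.4). On the left, use Jensen's inequality and (3.3), and subtract the constant $h^-$ from both constraints. This gives
$$\mu(\ell_p,\ell_p+h)\le N^da_N(p)+\lambda N^d(Lw^{d-2})^{-1/2}.\tag{3.5}$$
Let $V$ be a minimizer for this flat corridor. Reset $V=\ell_p$ off $Q_N^\circ$, at a cost of at most $ChN^{d-1}\le CN^d/L$.

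*Step 3: the barrier.* Let $\delta(k)=\min_i\operatorname{dist}(k_i,L\mathbb Z)$, and put
$$T=Q_N\cap\{\delta<s\},\qquad g=\ell_p+h\min\Big\{1,\frac{(\delta-3\kappa)_+}{s-6\kappa}\Big\}.$$
The region $Q_N\cap\{3\kappa<\delta<s-3\kappa\}$ splits into at most $CN^dL^{-1}s^{1-d}$ convex pieces of diameter at most $Cs$. On each piece $g$ is affine, with gradient within $2h/s$ of $p$. Insert the Dirichlet minimizers of these pieces into $g$, and call the result $Y$. By Lemma 2(a),
$$\mathbb EF(Y,T)\le\zeta\cdot\sum_T\nabla g+CN^dL^{-1}\Xi.\tag{3.6}$$

Within $Q_N^+$, the corridor constraints give
$$Y=\ell_p\le V\ \text{ where }\delta\le3\kappa,\qquad Y=\ell_p+h\ge V\ \text{ where }|\delta-s|\le3\kappa.$$
Also $V=Y=g$ on $Q_N^+\setminus Q_N^\circ$. Hence $V\vee Y$ has the deterministic boundary values $g$ for the Dirichlet problem in $T$. By Lemma 1,
$$\mathbb EF(V\vee Y,T)\ge\zeta\cdot\sum_T\nabla g-CN^d/L.\tag{3.7}$$

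Let $V'=V\wedge Y$ on $\{\delta<s\}$, and $V'=V$ elsewhere. The two definitions agree near $\{\delta=s\}$. By submodularity,
$$F(V',Q_N)\le F(V,Q_N)+F(Y,T)-F(V\vee Y,T).$$
Finally, $V'=\ell_p$ where $\delta\le3\kappa$. So $V'$ gives a competitor in each of the subcubes of side $L$, and $N^da_L(p)\le\mathbb EF(V',Q_N)$. Combine this with (3.5)–(3.7). ∎

## 4. Proofs of Theorems A, B and D

Let $g=1_{\{\ell_\nu>0\}}$. Extending competitors by flat data shows that
$$m(Q^\nu_{L+C},g)-CL^{d-2}\le\tau_L(\nu)\le m(Q^\nu_{L-C},g)+CL^{d-2}.$$
The divergence theorem gives $\sum_{Q^\nu_L}\nabla g=L^{d-1}\nu+O(L^{d-2})$. Lemmas 1 and 2(b) now give
$$-CL^{d-2}\le\mathbb E\tau_L(\nu)-\phi(\nu)L^{d-1}\le CL^{d-2}D_L(\nu).\tag{4.1}$$

**Proof of Theorem A.** Apply Proposition 6 with $\zeta=0$ and $H=w=s=\lceil L^{1/d}\rceil$. Then $\Xi\le Cs$, so $a_L(p)-a_{L^2}(p)\lesssim L^{-1+1/d}$. Summing along $L,L^2,L^4,\dots$ gives
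$$a_L(p)-\phi(p)\lesssim|p|\,L^{-1+1/d}.\tag{4.2}$$
Thus $D_L(\nu)\lesssim L^{1/d}$, and (4.1) gives the bound on the mean.

The proof of Lemma 3 also applies to $\tau_L$, with $V\le CL^{d-1}$. In a changed cell, one gives the constrained points their prescribed values. One also adds to $\Gamma$ the cells of the cube within distance $C$ of the plane $\nu^\perp$. This gives the fluctuation bound. ∎

**Proof of Theorem B.** Rescale $\nu$ to a vector $p^0$ with $|p^0|_\infty=1$. We may assume $p^0_d=1$. Take $\zeta$ from (1.1). Call $\beta>0$ *valid* if
$$e_r(q)\le C\big(r^{\beta-1}+|q-p^0|^2\big)\qquad\text{for all $q$ and all dyadic $r$}.$$
This inequality is automatic when $|q-p^0|\ge1/2$, and $\beta=1$ is valid.

Suppose that $\beta\le1$ is valid and that
$$\gamma(\beta):=2\beta+\tfrac12(d-2)(1+\beta)>1.$$
For $|p-p^0|\le1/2$, apply Proposition 6 with $s=\lceil L^{1/\gamma}\rceil$ and $H=w=\lceil s^{(1+\beta)/2}\rceil$. Then $\sqrt{L/w^{d-2}}\le s^\beta$, and
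$$\Xi\le C\big(s^\beta+H^2/s+s|p-p^0|^2\big).$$
Hence
$$a_L(p)-a_{L^2}(p)\lesssim L^{\beta/\gamma-1}+L^{1/\gamma-1}|p-p^0|^2.$$
Sum along $L,L^2,\dots$ and use (1.1). This shows that every $\beta'>\beta/\gamma(\beta)$ is valid.

So the infimum $\beta_*$ of the valid exponents satisfies $\beta_*=0$ or $\gamma(\beta_*)\le1$. For $d\ge4$ this forces $\beta_*=0$. For $d=3$ it forces $\beta_*\le1/5$. Since $D_L(\nu)\le CL^\beta$ for every valid $\beta$, (4.1) completes the proof. ∎

**Remark 7 (optimality).** The boundary layer produces an error of order $L^{d-2}$ even in the simplest model. Take nonconstant i.i.d. weights on $\mathbb Z^d$, and let $\nu$ have no zero coordinate. The flat interface has mean energy $\phi_{\rm flat}=|\nu|_1\,\mathbb EJ$ per unit area.

The sites with $0<x\cdot\nu\le\min_i|\nu_i|$ are pairwise nonadjacent and have positive density along the plane. Each has $d$ neighbours in each phase. Flipping them when this is favourable shows that $\phi(\nu)<\phi_{\rm flat}$.

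Apply Lemma 1 inside the boundary layer, and compute the mean energy of the flat interface in the layer. For large $L$ this gives
$$\mathbb E\tau_L(\nu)-\phi(\nu)L^{d-1}\ge\big(b(\phi_{\rm flat}-\phi(\nu))-C\big)L^{d-2},$$
with $C$ independent of $b$. The coefficient is positive for large fixed $b$.

**Proof of Theorem D.** We regard cell functions as piecewise constant functions on $\mathbb R^d$.

(1) Let $u=1_Z$ and $r=\lceil M^{1/2}\rceil$. Let $v(x)$ be the mean of $\hat u$ on $x+[0,r)^d$. With $A=[x]+Q_r$,
$$r^d\nabla v(x)=\sum_A\nabla\hat u+O(F(u,\partial A)).$$
Sum Corollary 4 over all translates of $Q_r$ and use Cauchy–Schwarz. This gives
$$\int\phi(\nabla v)\le(1+\lambda r^{-1/2})\mathcal F(Z).$$
Also $\|v-1_{[Z]}\|_{L^1}\le Cr\mathcal F(Z)$. By the coarea formula, $E=\{v>t\}$ works for some $t\in(0,1)$.

(2) Choose a dyadic $r\asymp M^{1/2}$, and let $R=M^{3/4}$. For a cube $Q$ of side $r$, half-spaces cut $Q^+$ in at most $N^C$ ways. By Lemma 3, the level-set identity and (4.2), w.o.p.
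$$m(Q,\ell_q)\le(1+\lambda r^{-1/2})\,r^d\phi(q)$$
for all $q$ and all such cubes in $B_{CN}(0)$.

Let $v$ be a smooth mollification of $1_E$ at scale $R$. For each dyadic cube $Q$ of side $r$, let $q_Q$ be the mean of $\nabla v$ on $Q$, and let $u_Q$ be the minimizer for $m(Q,\ell_{q_Q})$. Put
$$u=v|_{\mathbb Z^d}+\sum_Q(u_Q-\ell_{q_Q}).$$
By Jensen's inequality, $\sum_Qr^d\phi(q_Q)\le P_\phi(E)$. The usual bound on $\nabla^2v$ gives $\sum_QF(v-\ell_{q_Q},Q)\le C(r/R)P_\phi(E)$. Hence
$$F(u,\mathbb Z^d)\le(1+\lambda r^{-1/2}+Cr/R)P_\phi(E),\qquad\|\hat u-1_E\|_{L^1}\le CR\,P_\phi(E).$$
Take $Z=\{u>t\}$ for a suitable $t\in(0,1)$, noting that $|[Z]\triangle\{\hat u>t\}|\le C\mathcal F(Z)$. ∎

## 5. Proof of Theorem C

By isotropy and Theorem A, $\phi=\phi_0|\cdot|$ for some $\phi_0>0$. We may assume that $\nu=e_3$ and that the cube is axis-parallel. To improve on Theorem B, we use Proposition 6 with $H\ll w$. This requires a flatness estimate, which we improve together with the rate.

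### The induction statement

An *$N$-interface* is a binary $u$ with $u=1$ on $\{k_3>N\}$ and $u=0$ on $\{k_3<-N\}$. For $S\subset\mathbb Z^2$, write $F(u,S)=F(u,S\times\mathbb Z)$. Put
$$f(\xi)=\phi(\xi,1),\qquad z_u(k')=\sum_{k_3}\big(\hat u(k',k_3)-1_{\{k_3>0\}}\big).$$
The *excess* of $u$ over $S$ at slope $\xi\in\mathbb R^2$ is
$$X_\xi(u,S)=F(u,S)-\nabla\phi(\xi,1)\cdot\sum_{S\times\mathbb Z}\nabla\hat u=F(u,S)-\sum_S\big[f(\xi)+\nabla f(\xi)\cdot(\nabla z_u-\xi)\big].$$
It is additive in $S$ and submodular in $u$.

Let $\xi_*>0$ be a small constant, fixed in Lemma 8. By (2.1), for $|\xi|\le\xi_*$,
$$|X_\xi(u,S)-X_0(u,S)|\le C|\xi|\big(F(u,S)+\#S\big),\qquad X_\xi(u,S)\ge\tfrac12F(u,S)-C\,\#S.\tag{5.1}$$

For $0<\beta\le1/2$, let $\mathbf H(\beta)$ be the statement that the following two bounds hold for every $\xi_0<\xi_*$, uniformly in $|\xi|\le\xi_0$.

- **(U)** $a_r(\xi,1)-f(\xi)\lesssim r^{\beta-1}$.
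- **(L)** W.o.p., $X_\xi(u,S)\ge-\lambda r^{1+\beta}$ for all such $\xi$, all $r$, all $N$-interfaces $u$, and all squares $S\subset[-N,N]^2$ of side at most $r$.

By dyadic decomposition, (L) extends to rectangles with sides at most $r$.

To prove (L) for given $r$ and $\xi$, it suffices to consider an *extremal pair* $(u,S)$, meaning one that minimizes $X_\xi(u,S)$ in this class. For such a pair,
$$X_\xi(u,S\setminus S')\le0\qquad\text{for every square }S'\subset S.\tag{5.2}$$
Changing $u$ away from the boundary of $S$ does not affect the linear term. So Lemma 5 applies to $u$ there.

**Proof of $\mathbf H(1/2)$.** The bound (U) follows from (4.2).

For (L), take an extremal pair. By (5.1), we may assume that its excess is negative and that $S$ has side greater than $20\kappa$. Let $S_j$ be $S$ with a collar of width $4j\kappa$ removed. By (5.1) and (5.2),
$$F(u,S)\le Cr^2,\qquad F(u,S\setminus S_2)\le Cr.$$
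Corollary 4, applied to $S_1\times[-2N,2N]$, gives $X_\xi(u,S_1)\ge-\lambda r^{3/2}$. Finally, $X_\xi(u,S\setminus S_1)\ge-Cr$ by (5.1). ∎

### Flatness

**Lemma 8.** Assume $\mathbf H(\beta)$ and fix $\xi_0<\xi_*$. For a suitable factor $\lambda$, the following holds w.o.p. Let $|\xi|\le\xi_0$, let $u$ be an $N$-interface, and let $S\subset[-N,N]^2$ be a square of side $w$. Suppose that
$$\mathcal E:=X_\xi(u,S)_++\lambda w^{1+\beta}\le cw^2.$$
Then there are $t\in\mathbb R$ and an integer $\rho\asymp\sqrt{\mathcal E}$, with $\rho\le w/100$, such that
$$F\big(u,B_{3\rho}(k)\cap(S\times\mathbb Z)\big)\ge c_0\rho^2\quad\Longrightarrow\quad|k_3+\xi\cdot k'+t|\lesssim\sqrt{\mathcal E}.$$

*Proof.* Fix $\xi_1\in(\xi_0,\xi_*)$. The complement in $S$ of a square $S'\subset S$ is a union of at most four rectangles. By (L),
$$X_\xi(u,S')\le\mathcal E,\qquad X_\eta(v,S')\ge-\mathcal E\tag{5.3}$$
for all $|\eta|\le\xi_1$ and all $N$-interfaces $v$. Let $K$ be a large constant, let $R$ be the least power of two above $K\sqrt{\mathcal E}$, and put $\rho=R/8$.

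*Step 1: mean heights.* Let $S'\subset S$ have side $r\ge R$, and let $\bar\xi$ be the mean of $\nabla z_u$ on $S'$. By (5.3) and Taylor's formula,
$$\big(\nabla f(\eta)-\nabla f(\xi)\big)\cdot(\bar\xi-\xi)\le2\mathcal E/r^2+C|\eta-\xi|^2.$$
The map $\nabla f$ is a diffeomorphism near $0$. So we may choose $\eta$ such that the first factor has length $\sqrt{\mathcal E}/r$ and points along $\bar\xi-\xi$. This gives $|\bar\xi-\xi|\le C\sqrt{\mathcal E}/r$.

Thus the mean of $z_u-\xi\cdot k'$ over a square of side $r$ in $S$ is a $C\sqrt{\mathcal E}/r$-Lipschitz function of the position of the square. Two consequences follow. The means over nested squares of sides $r$ and $2r$ differ by at most $C\sqrt{\mathcal E}$. So do the means over any two squares of the largest dyadic side that fits in $S$. Hence all means over squares of side $R$ lie within $C\sqrt{\mathcal E}\log w$ of a single number $t$.

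*Step 2: there is only one sheet.* Let $k$ satisfy the hypothesis. Choose a square $S'\subset S$ of side $R$ such that $S'\times\mathbb Z$ contains $B_{3\rho}(k)\cap(S\times\mathbb Z)$. Fix a small $\alpha>0$. If $\xi_*$ is small and $K$ is large in terms of $\alpha$, then (5.1) and (5.3) give
$$F(u,S')\le(\phi_0+\alpha)R^2,\qquad F(v,S')\ge(\phi_0-\alpha)R^2\ \text{ for every $N$-interface }v.\tag{5.4}$$

Let $\theta_j$ be the mean of $\hat u$ on $S'\times\{j\}$, and put $F_j=F(u,S'\times[j-3\kappa,j+3\kappa])$. Then $\sum_jF_j\le CR^2$. The planar Poincaré inequality gives
$$\min(\theta_j,1-\theta_j)\le CF_j/R.\tag{5.5}$$
Call a level $j$ *pure* if $F_j\le\alpha R$. All but $CR/\alpha$ levels are pure. Since $\theta_j$ goes from $0$ to $1$, there are pure levels $j_0<j_1$ with
$$j_1-j_0\le CR/\alpha,\qquad\theta_{j_0}\le C\alpha,\qquad\theta_{j_1}\ge1-C\alpha.$$

Let $v$ equal $u$ on the levels $[j_0,j_1]$, equal $0$ below them, and equal $1$ above them. By purity, $u$ vanishes on the $\kappa$-ball around all but $C\alpha R^2+CR$ of the cells over $S'$ within $\kappa$ of level $j_0$. The corresponding statement holds at $j_1$. So
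$$F(v,S')\le F(u,S'\times[j_0,j_1])+C\alpha R^2.$$
By (5.4), the energy of $u$ over $S'$ outside the levels $[j_0,j_1]$ is at most $C\alpha R^2$.

For small $\alpha$, this energy is less than $c_0\rho^2$. Hence $k_3$ is within $3\rho$ of $[j_0,j_1]$.

The same energy bound controls the variation of $\theta_j$ outside $[j_0,j_1]$. It gives $\theta_j<1/2$ for $j\le j_0$ and $\theta_j>1/2$ for $j\ge j_1$. By (5.5), the mean of $z_u$ on $S'$ is
$$\sum_j(\theta_j-1_{\{j>0\}})=-j_0+O(R).$$
Combine this with Step 1. ∎

### The induction step

**Proposition 9.** $\mathbf H(\beta)$ implies $\mathbf H(\beta')$, where $\beta'=\beta/(1+\beta/2)$.

We fix $\xi_0<\xi_*$ and use $\mathbf H(\beta)$ on a slightly larger disc of slopes. Write $p=(\xi,1)$.

*Proof of (U).* In Section 3, take
$$s=w=\lceil L^{1/(1+\beta/2)}\rceil,\qquad H=\lceil w^{(1+\beta)/2}\rceil.$$
For large $L$ we have $\mathcal B\subset B_w(0)$. We claim that $h\lesssim H$.

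Call $j\in\mathbb Z$ *inner* if $B_{3w}(je_3)$ lies in the interior $K^\circ$ of a tile. Let $u_t=1_{\{U>t\}}$, and let $I_t$ be the number of inner $j$ such that $u_t$ is nonconstant on $je_3+\mathcal B$. Translation by $e_3$ shifts the levels by $1$. Also, $0$ fails to be inner with probability at most $Cw/N^2$. So stationarity gives
$$h\le C+\int_0^1\mathbb EI_t\,dt.$$

Let $S=[-3w,3w]^2$. Over a neighbourhood of $S$, each $u_t$ with $t\in[0,1]$ agrees with a $CN$-interface. Stationarity, the coarea formula, (3.1) and (U) give
$$\int_0^1\mathbb EX_\xi(u_t,S)\,dt=\#S\,\big(\mathbb EF(U,0)-f(\xi)\big)\lesssim w^{1+\beta}.$$
Let $\mathcal E_t$ be the quantity in Lemma 8 for $u_t$ and $S$. By (L), $\int_0^1\mathbb E\,\mathcal E_t\,dt\lesssim w^{1+\beta}$. Exceptional events are negligible here, because all quantities are at most $N^C$.

There are two cases.

- Suppose $\mathcal E_t\le cw^2$. Each counted $j$ gives a cell $k\in je_3+\mathcal B$ such that $u_t$ is nonconstant on $B_1(k)$. Lemmas 5 and 8 give $I_t\lesssim H+\sqrt{\mathcal E_t}$.
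- Suppose $\mathcal E_t>cw^2$. Lemma 5 at radius $w$ and (5.1) give $I_t\le CF(u_t,S)/w\le C\mathcal E_t/w$.

Taking expectations proves the claim.

Now apply Proposition 6 with $\zeta=\nabla\phi(p)$. For $|q-p|\le2h/w$, the bound (U) and the smoothness of $\phi$ give $e_r(q)\lesssim r^{\beta-1}+w^{\beta-1}$. Hence
$$L\big(a_L(p)-a_{L^2}(p)\big)\lesssim\sqrt{L/w}+w^\beta\lesssim L^{\beta'}.$$
Sum along $L,L^2,\dots$. ∎

*Proof of (L).* Let $w=\lceil r^{1/(1+\beta/2)}\rceil$, write $X=X_\xi$, and let $(u,S)$ be extremal. We must show that $X(u,S)\ge-\lambda rw^\beta$. By (5.1), we may assume that $w$ exceeds a large power of $\log N$. By $\mathbf H(\beta)$, we may assume that $S$ has side greater than $100w$.

*Step 1: a ring on which $u$ is flat.* Cut the collar of $S$ of width $30w$ along the grid $w\mathbb Z^2$ into $O(r/w)$ rectangles with sides at most $w$. Each has excess at least $-\lambda w^{1+\beta}$. Their total excess is nonpositive by (5.2). Hence
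$$\sum_{\text{rectangles }A}|X(u,A)|\lesssim rw^\beta\le w^{7/4}.\tag{5.6}$$

Choose rectangles $S_1\subset S_2$ such that $T=S_2\setminus S_1$ is a ring of grid squares, one square thick, at distance between $10w$ and $20w$ from the complement of $S$. For each square $Q$ of $T$, apply Lemma 8 to the concentric square $5Q$. This is allowed by (5.6).

Together with Lemma 5, it confines to a slab all cells $k$ over $3Q$ for which $u$ is nonconstant on $B_1(k)$. Since $u$ is an interface, there are $t_Q$ and $H_Q\ge1$ with
$$1_{\{\ell_p+t_Q-H_Q>0\}}\le u\le1_{\{\ell_p+t_Q+H_Q>0\}}\ \text{ over }3Q,\qquad\sum_QH_Q^2\lesssim rw^\beta.\tag{5.7}$$
If $Q$ and $Q'$ touch, then $|t_Q-t_{Q'}|\le H_Q+H_{Q'}+1$.

*Step 2: a barrier that crosses $u$.* Fix a large constant $C_1$. At each grid vertex $y$ of the ring, let $v(y)$ be the integer part of
$$\xi\cdot y+\max_{Q\ni y}(t_Q+H_Q)+C_1\qquad\text{or}\qquad\xi\cdot y+\min_{Q\ni y}(t_Q-H_Q)-C_1,$$
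according as $y$ lies on the inner or the outer boundary. Here $Q$ runs over the ring squares with vertex $y$.

Split each ring square into two triangles and interpolate linearly. On a triangle in $Q$,
$$|\nabla v-\xi|\le\frac Cw\max_{Q'\text{ touching }Q}H_{Q'}=o(1).$$
Extend $v$, by a fixed rule, to a $C$-Lipschitz function on the plane bounded by $CN$. Put $g=1_{\{k_3+v(k')>0\}}$. By (5.7), we have $g\ge u$ within $3\kappa$ of the inner boundary of the ring, and $g\le u$ within $3\kappa$ of its outer boundary.

Shrink each triangle by $4\kappa$. Over it, insert into $g$ the Dirichlet minimizer in the vertical prism of half-height $w$ around the plane $\{k_3+v(k')=0\}$. Call the result $Y$. There are only $N^C$ possible prisms, and each problem has size at most $Cw^2$. By Lemma 2(b), (U) and Lemma 3, the excess of $Y$ over each triangle is at most
$$Cw^2|\nabla v-\xi|^2+\lambda w^{1+\beta}.$$
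So (5.7) gives $X(Y,T)\lesssim rw^\beta$. Applying (L) on each ring square, with $CN$ in place of $N$, gives $X(u\vee Y,T)\ge-\lambda rw^\beta$.

*Step 3: pinning.* Let $u'=u$ over $S_1$, and $u'=u\wedge Y$ elsewhere. The two definitions agree near the boundary of $S_1$. Submodularity and (5.6) give
$$X(u',S_2)\le X(u,S_2)+X(Y,T)-X(u\vee Y,T)\le X(u,S)+\lambda rw^\beta.$$

Near the boundary of $S_2$ we have $u'=g$. The function $g$ is determined by $O(r/w)$ integers bounded by $CN$. The corresponding Dirichlet problem in $A=S_2\times[-CN,CN]$ has size at most $Cr^2$, and $\sum_{\partial A}|\nabla g|\le Cr$. Lemmas 3 and 1 therefore give
$$X(u',S_2)\ge-\lambda r\sqrt{r/w}\ge-\lambda rw^\beta.$$
Combining the last two displays proves (L). ∎

### Conclusion

We have $1/\beta'=1/\beta+1/2$. So finitely many applications of Proposition 9 give $\mathbf H(\beta)$ for some $\beta<\epsilon$. Then (U) and (4.1) prove the first assertion of Theorem C.

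Let $u$ be a minimizer for $\tau_L(e_3)$, and let $S$ be the base of the cube enlarged by $3\kappa$. By the first assertion and the fluctuation bound, w.o.p.
$$X_0(u,S)\le\tau_L-\phi_0L^2+CL\lesssim L^{1+\beta}.$$
Let $\rho$ and $t$ be given by Lemma 8.

Suppose that $|k_3|\ge4\rho$ and that $u$ is nonconstant on $B_1(k)$. Lemma 5 gives $F(u,B_{3\rho}(k))\ge c_0\rho^2$. All of this energy lies over $S$, because the exterior data jump only at height $0$. Hence $|k_3+t|\le H$ for some $H\lesssim L^{(1+\beta)/2}$.

So there are $2\kappa$ consecutive levels in $[4\rho,4\rho+2H+5\kappa]$ that contain no such cell. On these levels $u$ is constant, and it equals $1$ by the exterior data. Minimality then forces $u=1$ above them, since setting $u=1$ there removes all the energy there. The same argument applies below the plane. Since $\rho+H\lesssim L^{(1+\beta)/2}$, Theorem C follows. ∎
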